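\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\renewcommand{\H}{\mathrm{H}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Fset}{\mathbb{F}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Yam}{\mathcal{Y}}
\newcommand{\I}{\mathcal{I}}

\title{\bf Long connected sums\\ and Galois symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}\noindent
The ordinary Bauer--Furuta invariants detect connected sums of at most four symplectic 4-manifolds. We show that there is no such bound for the equivariant invariants of Galois coverings. An elementary abelian Galois group can be made to act freely on the torus of gluing parameters, and the resulting class in group homology survives. As an application, the Yamabe invariant is computed for the connected sum of any number of copies of any surface of general type whose fundamental group has infinite profinite completion. This includes all compact ball quotients. There are similar results for sums of different surfaces, and for finite fundamental groups.
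\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section*{\bf Introduction}

The Bauer--Furuta invariants~\cite{BF} differ from the Seiberg--Witten invariants in that they can survive connected sums. They do not survive many. The monopoles on a sum of $n+1$ symplectic 4-manifolds form an $n$-torus of gluing parameters, which represents the $n$-th power of the Hopf map, and the fourth power of the Hopf map is zero. Bauer~\cite{Bauer} has shown that, for summands with $b^1=0$, the invariant of a non-trivial sum can be non-zero only if there are at most four summands, each with $b^+\equiv3$ mod~$4$. See~\cite{FKM} for a general nilpotence theorem.

The geometric applications inherit these restrictions. LeBrun~\cite{LeBrun1} has computed the Yamabe invariant $\Yam(M)$ of a surface $M$ of general type in terms of its minimal model $M'$. Ishida and LeBrun~\cite{IshidaLeBrun} have proved the formula
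\begin{displaymath}
  \Yam(M_0\#\dots\#M_n)=-4\pi\Bigl(2\sum_{i}c_1^2(M_i')\Bigr)^{1/2}
  \eqno(*)
\end{displaymath}
for up to four such surfaces, with $b^1=0$ and under congruence conditions on $b^+$. There are extensions to $b^1>0$ for few summands~\cite{IshidaSasahira}, and $\mathrm{Pin}^-(2)$-monopoles allow one to add many summands of certain kinds which do not contribute to the right hand side~\cite{IMN}.

In this text the bound on the number of summands is removed by means of Galois symmetries. The use of coverings to see connected sums goes back to Kotschick, Morgan and Taubes~\cite{KMT}. On its own it does not help here, since a covering of a long sum is a long sum. What helps is the action of the Galois group. Szymik~\cite{Szymik} has defined equivariant Bauer--Furuta invariants, and he has observed that the groups they live in contain torsion which the ordinary invariants of the quotients do not see. The cohomological equivariant invariants have since been studied by Baraglia~\cite{Baraglia}. Our argument uses torsion which comes from the homology of the Galois group.

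Section~1 describes a covering with group $G=(\Zset/p)^n$ of a sum of $n+1$ symplectic manifolds. Section~2 contains the homotopy theory. It rests on the tom Dieck splitting and on the toral class in $\H_n(BG)$, which is familiar from the work of Conner and Floyd~\cite{ConnerFloyd}. Section~3 finds that class in the gluing parameters. The outcome is Theorem~\ref{thm:nonzero}: the equivariant invariant is non-zero, however large $n$ is.

Section~4 is about scalar curvature. Theorem~\ref{thm:equal} proves $(*)$ for any number of copies of a surface of general type, assuming only that its fundamental group has infinitely many subgroups of finite index. If some finite covering has $b^1>0$, this follows by an elementary cut and paste argument. The substance lies in the other case, where Theorem~\ref{thm:nonzero} is combined with a theorem of Mann and Segal on residually finite groups. Theorem~\ref{thm:different} allows different summands, for example arbitrary irreducible compact quotients of the bidisc, and Corollary~\ref{cor:finite} treats finite fundamental groups. The method says nothing about long sums of simply-connected surfaces.

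Unless stated otherwise, 4-manifolds are closed, connected, smooth and oriented. We write $kM$ for the connected sum of $k$ copies of $M$, and $\TT$ for the circle group.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Coverings of connected sums}

This section fixes the invariant to be used and the coverings to which it will be applied.

\subsection{The invariant}

Let $X\to Y$ be a Galois covering with finite group $G$. Choose on $Y$ a metric, a complex spin structure $\sigma_Y$, a spinor connection $A$ and an imaginary self-dual 2-form $\eta$, and pull all these back to $X$. Other spinor connections are written as $A+a$ with an imaginary 1-form $a$, and a gauge transformation $e^f$ sends $(\phi,a)$ to $(e^f\phi,a-\d f)$. We consider the monopole map
\begin{eqnarray*}
  \mu:\Omega^0(W^+)\oplus\d^*\Omega^2(i\Rset)&\longrightarrow&\Omega^0(W^-)\oplus\Omega^+(i\Rset)\\
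  (\phi,a)&\longmapsto&(D_{A+a}\phi,\;F^+_{A+a}-\phi^2-\eta)
\end{eqnarray*}
on $X$, in Sobolev completions of high regularity. Here $F$ is the curvature on the determinant line, and $\phi^2$ is the usual quadratic term. The first Betti number of $X$ may be positive. In that case $\mu$ is the fibre of the monopole map of~\cite{BF} over the point of the Picard torus $\Pic(X)$ given by $A$.

The map $\mu$ is $(\TT\times G)$-equivariant. By~\cite{BF}, it is the sum of a linear Fredholm map $\lambda$ and a compact map $\kappa$, and pre-images of bounded sets are bounded. For a large finite-dimensional invariant subspace $V$ of the target, and $U=\lambda^{-1}(V)$, the restriction of $\pr_V\mu$ to a large ball in $U$ therefore defines an equivariant map $S^U\to S^V$. Following~\cite{Szymik}, its stable class is denoted by $m_G(X,\sigma_X)$. Stabilisation is with respect to representations on which $\TT$ has weights $0$ and $1$. The class does not depend on the metric and the form $\eta$ on $Y$, and it vanishes if $\mu$ has no zeros.

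\subsection{The coverings}\label{sec:setting}

Let $n\geqslant1$, let $p$ be a prime, and let $G=(\Zset/p)^n$. Assume that we are given symplectic 4-manifolds $Y_0,\dots,Y_n$ and connected Galois coverings $X_i\to Y_i$ with group $G$ such that
\begin{equation}\label{eq:b1}
  b^1(X_i)=0\qquad\text{for all }i.
\end{equation}
For any $m\geqslant0$, consider
\begin{displaymath}
  Y=Y_0\#\dots\#Y_n\#m(S^1\times S^3).
\end{displaymath}
We build $Y$ with one neck from $Y_0$ to each of the other $Y_i$, and with $m$ necks that have both ends on $Y_0$. Joining the $X_i$ by a free $G$-orbit of necks over each of these gives a Galois covering $X\to Y$ with group $G$.

Let $\chi_0$ be the trivial character of $G$, and let $\chi_1,\dots,\chi_n$ be a basis of the character group. The rule $g\cdot(t_1,\dots,t_n)=(\chi_1(g)t_1,\dots,\chi_n(g)t_n)$ defines a free action of $G$ on the torus $\TT^n$. This action will always be understood.

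Let $\sigma_i$ be the canonical complex spin structure of $Y_i$, twisted by the flat line bundle associated with $\chi_i$. Its pullback to $X_i$ is the canonical structure of $X_i$, with the natural $G$-action multiplied by $\chi_i$. Let $\sigma_Y$ be the structure on $Y$ which restricts to the $\sigma_i$. The twisting does not affect its real Chern class. The Dirac operator of $\sigma_Y$ has index
\begin{displaymath}
  r=\sum_{i=0}^n\frac{1+b^+(Y_i)}{2},
\end{displaymath}
and each term of this sum is an integer.

Since $G$ acts freely, the equivariant indices of elliptic operators pulled back from the quotient are multiples of the regular representation. Thus the Dirac operator on $X$ has index $r\,\Cset G$. By~\eqref{eq:b1}, also $\Rset\oplus\H^+(X_i)$ is isomorphic to $(1+b^+(Y_i))\Rset G$; compare~\cite[Section~4.2]{Szymik}. Write $U=U_0\oplus U_1$ and $V=V_0\oplus V_1$ according to the weight of $\TT$. Then
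\begin{equation}\label{eq:index}
  [U_1]-[V_1]=r[\Cset G]
  \qquad\text{and}\qquad
  [V_0]-[U_0]=2r[\Rset G]-(n+1)[\Rset].
\end{equation}
As $2r\geqslant2(n+1)$, we have
\begin{equation}\label{eq:gap}
  \dim V_0^H-\dim U_0^H\geqslant2
\end{equation}
for all subgroups $H$ of $G$.

One arithmetic assumption will be needed. Let $q(n)$ be the product of the orders of the stable homotopy groups $\pi_1,\dots,\pi_n$ of spheres. We assume that
\begin{equation}\label{eq:divisible}
  \text{the $p$-part of $q(n)$ divides $r$.}
\end{equation}
The first $p$-torsion occurs in $\pi_{2p-3}$, so that this is no condition if $n<2p-3$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf An obstruction in group homology}

This section gives a criterion for an equivariant map $S^U\to S^V$ to be stably essential. Only~\eqref{eq:index}, \eqref{eq:gap} and~\eqref{eq:divisible} will be used.

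Suppose that $G$ acts freely on the zero set modulo $\TT$. Then the zero set defines a class in $\H_n(BG)$. It is not clear that this class is an invariant, because the zero set of a homotopy will have points with non-trivial isotropy. We will see that~\eqref{eq:divisible} allows these to be split off. References for the equivariant stable homotopy theory are~\cite{tomDieck} and~\cite{LMS}.

\subsection{Thom spectra}

Let $L$ be a complex line bundle on a finite complex $K$. The following is a weak form of the finiteness of the $J$-groups.

\begin{prop}\label{prop:J}
If $\dim K\leqslant n+1$, there are a complex bundle $B$ of some rank $k$ with $B\oplus rL\cong\Cset^{k+r}$, and a fibrewise pointed map $u:S^B\to S^{\Cset^k}$ over $K$ whose degree on the fibres is a constant prime to $p$.
\end{prop}

\begin{proof}
We need a stable fibrewise map of degree prime to $p$ from the sphere bundle of $r(1-L)$ to the trivial one. It suffices to treat the Hopf bundle on $\Cset P^j$ for $2j\leqslant n+1$. Suppose that such a map $u$, of degree $d$, has been found for $c(1-L)$ over $\Cset P^{j-1}$. On the boundary of the next cell, over which the bundle is trivial, it is an element $d+o$ of the stable cohomotopy ring $\Zset\oplus\pi_{2j-1}$ of $S^{2j-1}$. It extends if and only if $o=0$.

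Write the order of $\pi_{2j-1}$ as $st$, where $s$ is a power of $p$ and $t$ is prime to $p$. Since $o^2=0$, we have $t(d+o)^s=td^s$. Hence $t$ times the $s$-th fibrewise smash power of $u$ extends, and this solves the problem for $sc(1-L)$ over $\Cset P^j$. The induction starts with $c=1$ over a point, and it ends with a divisor of the $p$-part of $q(n)$. By~\eqref{eq:divisible}, a further smash power gives the result.
\end{proof}

Now let $N$ be a $G$-space with the homotopy type of a finite $G$-CW-complex, and let $L$ be a $G$-equivariant line bundle on $N$. Consider the virtual $G$-bundle
\begin{equation}\label{eq:xi}
  \xi=r\,\Cset G\otimes(L-1),
\end{equation}
and let $N^{-\xi}$ be the Thom $G$-spectrum of its negative.

\begin{prop}\label{prop:injective}
The map $\pi_n^G(EG_+\wedge N^{-\xi})\to\pi_n^G(N^{-\xi})$ is injective after localisation at $p$.
\end{prop}

\begin{proof}
The restriction of $\Cset G$ to a subgroup $H$ does not change if it is tensored with a character. Hence the fibre of $\xi$ at an $H$-fixed point is zero as a virtual $H$-representation. It follows that $N^{-\xi}$ has one cell $G/H_+\wedge S^j$ for each cell $G/H\times D^j$ of $N$. Cells of dimension at least $n+2$ have no effect on either group in the statement. We may therefore replace $N$ by its $(n+1)$-skeleton~$K$.

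Forget the action and choose $B$ and $u$ as in Proposition~\ref{prop:J}. The bundle $\bigoplus_{g\in G}g^*B$ is a $G$-bundle by permutation of the summands. Since $L$ is equivariant, the same construction turns $L$ into $\Cset G\otimes L$. Therefore
\begin{displaymath}
  \bigoplus_{g\in G}g^*B-k\,\Cset G=-\xi.
\end{displaymath}
The fibrewise smash product $\bigwedge_{g\in G}g^*u$ is $G$-equivariant, and so it induces a map of $G$-spectra
\begin{equation}\label{eq:untwist}
  K^{-\xi}\longrightarrow\Sigma^\infty K_+.
\end{equation}
Let $d$ be the degree of $u$. Over a point with isotropy group $H$, the smash product has degree $d^{|G/H'|}$ on the fixed points of any subgroup $H'$ of $H$. It is thus a $p$-local stable $H$-equivalence. By induction over the cells, \eqref{eq:untwist} is a $p$-local $G$-equivalence.

It remains to prove the statement for $\Sigma^\infty K_+$. There, the map in question is the inclusion of the summand for the trivial subgroup in the tom Dieck splitting.
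\end{proof}

\subsection{The criterion}

Let $f:S^U\to S^V$ be a pointed $(\TT\times G)$-map without zeros on $U_0$. Consider the $G$-manifold
\begin{displaymath}
  P=U_0\times(U_1\setminus0)/\TT,
\end{displaymath}
and let $L$ be the line bundle on $P$ whose sections are the functions of weight one. Near its zeros, $f$ is a section of the bundle $E=V_0\oplus(V_1\otimes L)$, with compact zero set. The tangent bundle of $P$ satisfies $TP\oplus\Rset\cong U_0\oplus(U_1\otimes L)$. By~\eqref{eq:index}, this gives
\begin{equation}\label{eq:tangent}
  TP-E=\Rset^n+\xi
\end{equation}
as virtual real $G$-bundles, with $\xi$ as in~\eqref{eq:xi}. In particular, $TP-E$ has a $G$-invariant orientation.

Suppose that the zero set has an invariant open neighbourhood $O$ in $P$ with a $G$-map $\Theta:O\to\TT^n$. Then $G$ acts freely on $O$. A small generic perturbation of $f$ cuts out a closed oriented $n$-manifold $Z$ in $O$. Let $\deg(f,\Theta)$ be the degree of $\Theta$ on $Z$. This integer does not depend on the perturbation, which need not be $G$-equivariant.

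\begin{prop}\label{prop:criterion}
If $\deg(f,\Theta)$ is prime to $p$, then the equivariant stable class of $f$ is non-zero.
\end{prop}

\begin{proof}
Stabilisation changes neither the zero set nor the degree. So assume that there is an equivariant homotopy $h$ from $f$ to the constant map at infinity.

We first remove the $\TT$-fixed zeros. The restriction of $h$ to $S^{U_0}\times[0,1]$ misses $0$ at both ends. The cells of type $G/H$ in this space have dimension at most $\dim U_0^H+1$, which is less than $\dim V_0^H$ by~\eqref{eq:gap}. Hence the restriction can be deformed off $0$, equivariantly and relative to the ends and the base-point. We extend the deformation to all of $S^U\times[0,1]$. Now $h$ has a compact zero set in $N=P\times[0,1]$, and this meets the boundary only in $O\times0$.

In view of~\eqref{eq:tangent}, the equivariant Pontryagin--Thom construction for the section $f$ gives an element of $\pi_n^G(O^{-\xi})$. No transversality is needed for this. Since $O$ is free, the element lifts uniquely to $\pi_n^G(EG_+\wedge O^{-\xi})$. Let $\beta$ be its image in $\pi_n^G(EG_+\wedge N^{-\xi})$. The same construction for $h$ shows that $\beta$ maps to zero in $\pi_n^G(N^{-\xi})$. The space $N$ is equivariantly homotopy equivalent to the projective space of $U_1$, so that Proposition~\ref{prop:injective} applies. Thus $\beta$ is $p$-locally zero.

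The Adams isomorphism identifies $\pi_n^G(EG_+\wedge N^{-\xi})$ with $\pi_n$ of the Thom spectrum of $-\xi$ over $EG\times_GN$. The Hurewicz map, the Thom isomorphism and the projection lead from there to $\H_n(BG;\Fset_p)$. Since $O$ is free, we may take $Z$ to be $G$-invariant. Then the image of $\beta$ is the class of $Z/G\to BG$. This map factors through $\TT^n/G$, and we get
\begin{displaymath}
  \deg(f,\Theta)\cdot[\TT^n/G]=0\qquad\text{in }\H_n(BG;\Fset_p).
\end{displaymath}
But $[\TT^n/G]$ is the cross product of $n$ generators of $\H_1(B\Zset/p;\Fset_p)$, and this is non-zero by the K\"unneth theorem. Hence $p$ divides $\deg(f,\Theta)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Gluing parameters}

We return to the covering $X\to Y$ of Section~\ref{sec:setting} and construct a map $\Theta$ of degree $\pm1$ for its monopole map. The construction is equivariant, but needs only compactness. The computation of the degree needs gluing, but no equivariance.

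\subsection{Relative phases}

Choose on each $Y_i$ a metric which is compatible with the symplectic form and flat near the points where necks are attached. By Taubes' theorem~\cite{Taubes}, see also~\cite{HutchingsTaubes}, there is a perturbation $\eta_i$ for which the Seiberg--Witten equations for the canonical structure on $X_i$ have exactly one solution up to gauge, and the Seiberg--Witten invariant is $\pm1$. (Note that $b^+(X_i)\geqslant3$.) The perturbation is the self-dual curvature of the canonical connection $A_i$ plus a large imaginary multiple of the symplectic form. The solution consists of $A_i$ and a non-zero constant multiple $\phi_i$ of the canonical spinor. All of these are pulled back from $Y_i$. With our twisted action, $\eta_i$ and $A_i$ are therefore invariant, and
\begin{equation}\label{eq:weights}
  g\cdot\phi_i=\chi_i(g)\phi_i.
\end{equation}

Fix small disjoint balls around the attaching points, and let $K_i\subset X_i$ be the complement of their pre-images. This is a compact connected $G$-manifold with $b^1(K_i)=0$. We take the reference connection $A$ to agree with $A_i$ on $K_i$. For a 1-form $a$ on $X$, let $f_i(a)$ be the function on $K_i$ with mean zero whose differential is the $L^2$-projection of $a|_{K_i}$ to the exact forms. Define
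\begin{displaymath}
  z_i(\phi,a)=\bigl\langle e^{f_i(a)}\phi,\phi_i\bigr\rangle_{L^2(K_i)}\in\Cset.
\end{displaymath}
Every gauge transformation has the form $e^f$ on $K_i$, and it multiplies $z_i$ by the exponential of the mean of $f$. In particular, $|z_i|$ is gauge invariant. By~\eqref{eq:weights}, an element $g$ of $G$ multiplies $z_i$ by $\chi_i(g)$.

Let $\mathcal O$ be the open subset of the source of $\mu$ where none of the $z_i$ vanishes. The relative phases
\begin{displaymath}
  \Theta_i=\frac{z_i/z_0}{|z_i/z_0|},\qquad i=1,\dots,n,
\end{displaymath}
define a $G$-map $\Theta:\mathcal O/\TT\to\TT^n$.

We now choose metrics with thin necks. Let $\varepsilon>0$ be small, and let $\rho$ be the distance from an attaching point. Multiply the flat metric by $1+\delta^2/\rho^2$; the result has positive scalar curvature. Cut off the second summand between $\rho=\varepsilon/2$ and $\rho=\varepsilon$, and cut off the first one where $\rho$ is much smaller than $\delta$. If $\delta$ is small enough in terms of $\varepsilon$, the new metric has $\scal\geqslant-1$ for $\rho\leqslant\varepsilon$, it has $\scal>0$ for $\rho\leqslant\varepsilon/2$, and it ends in a round cylinder. Truncate and join these ends so that the cylindrical parts of the necks have length $T$. Let $\eta$ be given by the $\eta_i$, cut off so as to vanish for $\rho\leqslant\varepsilon$ and to be unchanged for $\rho\geqslant2\varepsilon$. All this is done on $Y$ and pulled back to $X$.

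\begin{prop}\label{prop:compact}
If $\varepsilon$ is small enough, then for all $T$, every solution of the perturbed Seiberg--Witten equations on $X$ has $z_i\not=0$ for all $i$. This remains true after sufficiently small changes of $\eta$ supported in the $K_i$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of solutions with $z_i=0$ for some $i$, along which $\varepsilon$ and the changes of $\eta$ tend to zero. The form $\eta$ and the negative part of the scalar curvature are uniformly bounded, both pointwise and in $L^2$. The Weitzenb\"ock formula then bounds $\phi$ pointwise and in $L^4$. This bounds $F^+$ in $L^2$, and by Chern--Weil theory it bounds $F$ in $L^2$. So, after gauge transformations, a subsequence converges smoothly on compact subsets of the complement of the attaching points in $X_i$. The limit solves the equations with perturbation $\eta_i$. It has a bounded spinor and square-integrable curvature.

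Such singularities are removable. Indeed, near a puncture the curvature is a closed $L^2$-form on the whole ball. As the punctured ball is simply-connected, there is a gauge in which the connection form is co-closed and in $L^2_1$. The bounded spinor solves the Dirac equation weakly across the puncture, and elliptic regularity applies.

The limit is therefore a solution on $X_i$, and so it is gauge equivalent to Taubes' solution. Hence $|z_i|$ converges to $\|\phi_i\|^2_{L^2(K_i)}>0$, a contradiction.
\end{proof}

\subsection{The degree}

Fix such an $\varepsilon$. The zeros of $\mu$ form a compact subset of $\mathcal O$, so that $\deg(\mu,\Theta)$ is defined, just as in finite dimensions.

\begin{prop}\label{prop:degree}
If $T$ is large, then $\deg(\mu,\Theta)=\pm1$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the graph with vertices $0,\dots,n$ which has an oriented edge for each neck of $X$, and let $\mathcal E$ be its set of edges. By~\eqref{eq:b1}, we have $\H^1(X;\Zset)=\H^1(\Lambda;\Zset)$. Choose points $x_i$ in $K_i$. For an edge $e$ from $i$ to $j$, choose a path $\gamma_e$ from $x_i$ to $x_j$ which runs once through that neck and through no other.

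A configuration with all $z_i\not=0$ can be put into a gauge in which $f_i(a)=0$ and $z_i>0$ for all $i$, and this gauge is unique on the $K_i$. Let $\theta_e\in\TT$ be the holonomy $\exp\int_{\gamma_e}a$ in such a gauge. In an arbitrary gauge,
\begin{equation}\label{eq:holonomy}
  \theta_e=e^{\ell_e(a)}\frac{z_j/z_i}{|z_j/z_i|},
  \qquad
  \ell_e(a)=\int_{\gamma_e}a+f_i(a)(x_i)-f_j(a)(x_j).
\end{equation}
This gives a map $\theta:\mathcal M\to\TT^{\mathcal E}$ on the full Seiberg--Witten moduli space of $X$.

We use the gluing theorem for monopoles along round 3-spheres; see~\cite[Part~II]{Froyshov} for a version with several necks, which need not separate. In our situation it reads as follows. Make a small generic change of $\eta$ in the $K_i$. For $T=\infty$, the moduli space on each of the $n+1$ manifolds with cylindrical ends is then a finite set of regular irreducible points. Their signed number is the Seiberg--Witten invariant of $X_i$. For large finite $T$, the space $\mathcal M$ is regular, and it is a disjoint union of tori, one for each choice of $n+1$ such points. The holonomies through the necks map each torus to $\TT^{\mathcal E}$ with degree the product of the signs of these points, up to an overall sign. It follows from Taubes' theorem that $\theta$ has degree $\pm1$.

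Let $\pi:\mathcal M\to\Pic(X)$ be given by the harmonic part of $a$. For a cycle in $\Lambda$, the corresponding product of the $\theta_e^{\pm1}$ is the holonomy of $a$ around a loop in $X$. This is homotopic to the holonomy of the harmonic part, which is a coordinate of $\pi$. Choose an edge $e(i)$ from $0$ to $i$ for each $i\geqslant1$. These edges form a spanning tree, so that together with a basis of the cycles they form a basis of $\Zset^{\mathcal E}$. Hence
\begin{displaymath}
  (\theta_{e(1)},\dots,\theta_{e(n)},\pi):\mathcal M\longrightarrow\TT^n\times\Pic(X)
\end{displaymath}
has degree $\pm1$. So its first component has degree $\pm1$ on a regular fibre of $\pi$.

The zero set of $\mu$ modulo $\TT$ is the fibre of $\pi$ over the origin, and a nearby regular fibre is the zero set of a small perturbation of $\mu$. Finally, scaling $\ell_{e(i)}$ to zero in~\eqref{eq:holonomy} gives a homotopy from $\theta_{e(i)}$ to $\Theta_i$ on $\mathcal O/\TT$.
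\end{proof}

\subsection{Non-vanishing}

The pieces can now be put together.

\begin{thm}\label{thm:nonzero}
Let $G=(\Zset/p)^n$ with $n\geqslant1$. Let $Y_0,\dots,Y_n$ be symplectic 4-manifolds which have connected $G$-coverings with $b^1=0$, and assume~\eqref{eq:divisible}. Then the invariant $m_G(X,\sigma_X)$ of the covering
\begin{displaymath}
  X\longrightarrow Y=Y_0\#\dots\#Y_n\#m(S^1\times S^3)
\end{displaymath}
is non-zero. In particular, the unperturbed Seiberg--Witten equations for $\sigma_X$ have a solution for every metric pulled back from $Y$.
\end{thm}

\begin{proof}
Use the metric and the perturbation from Proposition~\ref{prop:degree}. Since $\kappa$ is compact, $\pr_V\kappa$ converges to $\kappa$ uniformly on a fixed large ball as $V$ increases. For large $V$, all zeros in that ball of the maps
\begin{displaymath}
  \lambda+(1-t)\kappa+t\pr_V\kappa,\qquad 0\leqslant t\leqslant1,
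\end{displaymath}
therefore lie close to the zeros of $\mu$, and in particular in $\mathcal O$. So the degree of $\Theta$ does not depend on $t$. For $t=1$ the zeros lie in $U=\lambda^{-1}(V)$, and the degree is that of the finite-dimensional approximation $f$. Thus $f$ has no zeros on $U_0$, and $\deg(f,\Theta)=\pm1$. Now apply Proposition~\ref{prop:criterion}.
\end{proof}

For comparison, the ordinary invariant of $X_0\#\dots\#X_n$ vanishes for $n\geqslant4$ by~\cite{Bauer}. Note also that the theorem allows summands with $b^+(Y_i)=1$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\bf Yamabe invariants}

Every metric on $Y$ lifts to an invariant metric on $X$. Theorem~\ref{thm:nonzero} therefore has consequences in which no group action appears.

\subsection{General results}

For a 4-manifold $M$, let $\I(M)$ be the infimum of $\int_M\scal^2$ over all metrics. We will use the following known facts.

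\begin{list}{}{\leftmargin24pt\labelwidth24pt\itemsep3pt\topsep5pt}
\item[(1)] If $\Yam(M)\leqslant0$, then $\I(M)=\Yam(M)^2$. Otherwise $\I(M)=0$. See~\cite{LeBrun2}.
\item[(2)] One has $\I(M\#N)\leqslant\I(M)+\I(N)$, see~\cite{Kobayashi}. Surgery on a circle does not increase $\I$, see~\cite{PeteanYun}.
\item[(3)] If the unperturbed Seiberg--Witten equations have a solution, then the metric satisfies $\int\scal^2\geqslant32\pi^2(c_1^+)^2$. Here $c_1^+$ is the self-dual part of the Chern class of the complex spin structure. See~\cite{LeBrun1}.
\item[(4)] A surface $M$ of general type with minimal model $M'$ has $\I(M)=32\pi^2c_1^2(M')$. See~\cite{LeBrun1}.
\end{list}

By (1), (2) and (4), the formula $(*)$ for surfaces of general type is equivalent to the lower bound
\begin{equation}\label{eq:lower}
  \I(M_0\#\dots\#M_n)\geqslant32\pi^2\sum_ic_1^2(M_i').
\end{equation}
We will prove such bounds for symplectic manifolds. From now on, a prime as in $M'$ indicates a symplectic manifold from which $M$ is obtained by blowing up finitely many points, possibly none. The coverings of $M$ are then blow-ups of the corresponding coverings of $M'$.

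\begin{prop}\label{prop:estimate}
In the situation of Theorem~\ref{thm:nonzero}, one has
\begin{displaymath}
  \I(Y)\geqslant32\pi^2\sum_ic_1^2(Y_i').
\end{displaymath}
\end{prop}

\begin{proof}
We argue as in~\cite{LeBrun1}. The real Chern class of $\sigma_Y$ is $c-e$, where $c$ is the sum of the $c_1(Y_i')$ and $e$ is the sum of the exceptional classes. Given a metric on $Y$, apply (3) on $X$ and divide by the order of $G$. This gives $\int_Y\scal^2\geqslant32\pi^2((c-e)^+)^2$. Complex conjugation in the summands $\overline{\Cset P}{}^2$ gives a diffeomorphism of $Y$ which fixes $c$ and reverses $e$. So the same inequality holds for $c+e$. The mean of the two right hand sides is at least $32\pi^2(c^+)^2$, and $(c^+)^2\geqslant c^2$.
\end{proof}

The same argument, with Taubes' theorem in place of Theorem~\ref{thm:nonzero}, gives the known bound
\begin{equation}\label{eq:single}
  \I(M)\geqslant32\pi^2c_1^2(M')
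\end{equation}
for a single symplectic manifold with $b^+>1$.

\begin{cor}\label{cor:finite}
Let $M_0,\dots,M_n$ be surfaces of general type whose fundamental groups are finite and map onto $(\Zset/p)^n$, where $2p-3>n$. Then $(*)$ holds.
\end{cor}

\begin{example}
The classical Godeaux surface $M$ has fundamental group $\Zset/5$, and $b^+=c_1^2=1$. Hence $\Yam(M\#M)=-8\pi$.
\end{example}

\subsection{Equal summands}

For infinite fundamental groups, the hypotheses of Theorem~\ref{thm:nonzero} can be arranged on a finite covering. This rests on two results from group theory. Mann and Segal~\cite{MannSegal} have shown that a finitely generated residually finite group is virtually soluble if there is a bound on the number of generators needed for the subgroups of its finite quotients. Guralnick~\cite{Guralnick} and Lucchini~\cite{Lucchini} have shown that a finite group can be generated by $d+1$ elements if each of its Sylow subgroups can be generated by $d$ elements.

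\begin{prop}\label{prop:rank}
Let $\Gamma$ be a finitely generated group with infinitely many subgroups of finite index, all of which have finite abelianisation. Then for every $d$ there are a prime $p$ and a subgroup of finite index in $\Gamma$ which maps onto $(\Zset/p)^d$.
\end{prop}

\begin{proof}
The image of $\Gamma$ in its profinite completion is infinite and residually finite. It is not virtually soluble, since otherwise the derived series would give a subgroup of finite index with infinite abelianisation. So some subgroup of a finite quotient of $\Gamma$ needs more than $d$ generators. One of its Sylow subgroups then needs at least $d$ generators, and therefore maps onto $(\Zset/p)^d$. Take its pre-image in $\Gamma$.
\end{proof}

\begin{thm}\label{thm:equal}
Let $M$ be a symplectic 4-manifold whose fundamental group has infinitely many subgroups of finite index. Then
\begin{displaymath}
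  \I(kM)\geqslant32\pi^2k\,c_1^2(M')
\end{displaymath}
for all $k\geqslant1$. If $M$ is a surface of general type with minimal model $M'$, then
\begin{displaymath}
  \Yam(kM)=-4\pi\sqrt{2k\,c_1^2(M')}=\sqrt{k}\;\Yam(M).
\end{displaymath}
\end{thm}

\begin{proof}
It suffices to prove the inequality, and we may assume $c_1^2(M')>0$. By~(2), we may also assume $k\geqslant2$. If $\tilde M\to M$ is a connected covering of degree $d$, then $k$ copies of it can be joined to give a covering
\begin{equation}\label{eq:cover}
  k\tilde M\#m(S^1\times S^3)\longrightarrow kM
\end{equation}
of degree $d$, with $m=(d-1)(k-1)$. There are two cases.

Suppose first that all finite coverings of $M$ have $b^1=0$. Let $n=k-1$, and choose $t$ with $2^t\geqslant q(n)$. By Proposition~\ref{prop:rank}, some subgroup of finite index in $\pi_1(M)$ maps onto $(\Zset/p)^{n+t}$ for some prime $p$. Let $\tilde M$ be the covering which belongs to the pre-image of a subgroup $(\Zset/p)^n$. It has a connected $(\Zset/p)^n$-covering. The integer $(1+b^+)/2$ is multiplicative in coverings with $b^1=0$, so that its value on $\tilde M$ is divisible by $p^t$. Hence~\eqref{eq:divisible} holds if all the $Y_i$ are taken to be $\tilde M$. Apply Proposition~\ref{prop:estimate} to the source of~\eqref{eq:cover}. This gives
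\begin{displaymath}
  d\cdot\I(kM)\geqslant32\pi^2kd\,c_1^2(M'),
\end{displaymath}
as required.

Suppose now that some covering $\tilde M$ of finite degree $d$ has $b^1>0$. Choose a connected non-separating oriented hypersurface $\Sigma$ in $\tilde M$ which misses the balls used for the necks. Let $\tilde M_j$ be the associated cyclic covering of degree $j$. The source of~\eqref{eq:cover} contains $k$ copies of $\Sigma$. The cyclic covering of degree $j$ associated with their union is the sum of $k\tilde M_j$ with copies of $S^1\times S^3$. Cut each of the $k$ summands $\tilde M_j$ along one lift of $\Sigma$, and reglue the pieces in a cycle. The result is the sum of the single manifold $\tilde M_{kj}$ with copies of $S^1\times S^3$.

A metric on $kM$ lifts to the covering. It gives a metric on the reglued manifold after an interpolation on collars of the $k$ hypersurfaces, and this interpolation does not depend on $j$. The summands $S^1\times S^3$ can be removed by surgery on circles. By (2), we obtain
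\begin{displaymath}
  \I(\tilde M_{kj})\leqslant dj\int_{kM}\scal^2+C
\end{displaymath}
with $C$ independent of $j$. Since $c_1^2\leqslant4+5b^+$ for every almost complex 4-manifold, and $c_1^2(M')>0$, we have $b^+(\tilde M_{kj})>1$ for large $j$. By~\eqref{eq:single}, the left hand side is then at least $32\pi^2dkj\,c_1^2(M')$. Divide by $dj$ and let $j$ tend to infinity.
\end{proof}

\begin{example}
The hypothesis holds whenever the fundamental group has a linear representation with infinite image, since finitely generated linear groups are residually finite. In particular, it holds for all compact quotients of the ball and of the bidisc. A fake projective plane $M$ has $c_1^2=9$, so that $\Yam(kM)=-12\pi\sqrt{2k}$ for all $k$.
\end{example}

\subsection{Different summands}

For different summands, one needs a common prime and coverings of nearly the same degree. For linear groups, both come from strong approximation. We use it in the following form, see~\cite[Window~9]{LubotzkySegal}. Let $\Gamma$ be a finitely generated linear group over $\Cset$ which is not virtually soluble. Then there are a subgroup $\Gamma_1$ of finite index and a non-trivial connected semisimple algebraic group $\mathbf H$ over $\mathbb Q$ such that $\Gamma_1$ maps onto $\prod_\ell\mathbf H(\Fset_\ell)$, for every finite set of sufficiently large primes~$\ell$.

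\begin{prop}\label{prop:degrees}
Let $\Gamma$ be such a group, and let $p$, $n$ and $\varepsilon>0$ be given. For every sufficiently large $D$, there is a subgroup of $\Gamma$ which maps onto $(\Zset/p)^n$ and has index between $D$ and $(1+\varepsilon)D$.
\end{prop}

\begin{proof}
By Chebotarev's theorem, there are infinitely many primes $\ell\equiv1$ mod~$p$ at which a given maximal torus of $\mathbf H$ splits. For these, $\mathbf H(\Fset_\ell)$ has an element of order $p$. Fix $n$ large primes of this kind, and a subgroup $(\Zset/p)^n$ in the corresponding product. Now add one more factor $\mathbf H(\Fset_\ell)$, with $\ell$ variable, and take the pre-image of $(\Zset/p)^n\times1$ in $\Gamma_1$. It maps onto $(\Zset/p)^n$, and its index is a constant times $|\mathbf H(\Fset_\ell)|$. This order is asymptotic to $\ell^{\dim\mathbf H}$, and the ratio of consecutive primes tends to~$1$.
\end{proof}

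\begin{thm}\label{thm:different}
Let $M_0,\dots,M_n$ be surfaces of general type, any number of them. Suppose that each $\pi_1(M_i)$ has a complex linear representation with infinite image, and that all finite coverings of the $M_i$ have $b^1=0$. Then $(*)$ holds.
\end{thm}

\begin{proof}
We may assume $n\geqslant1$. Fix a prime $p$ with $2p-3>n$, and fix $\varepsilon>0$. The images of the representations are not virtually soluble, by the assumption on $b^1$. So Proposition~\ref{prop:degrees} gives an integer $D$ and coverings $Y_i\to M_i$ of degrees between $D$ and $(1+\varepsilon)D$ which satisfy the hypotheses of Theorem~\ref{thm:nonzero}.

Take a metric on $M=M_0\#\dots\#M_n$, and cut $M$ along $n$ spheres into the punctured $M_i$. For each of the $2n$ boundary spheres, fix an extension of the metric over a ball. Now pass to the coverings of the pieces. Over each of the $n$ spheres, glue $D$ pairs of boundary components together again, and close the remaining ones with the chosen balls. At most $2n\varepsilon D$ balls are needed. This gives a metric on a manifold $Y=Y_0\#\dots\#Y_n\#m(S^1\times S^3)$. By Proposition~\ref{prop:estimate},
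\begin{displaymath}
  32\pi^2D\sum_ic_1^2(M_i')\leqslant\int_Y\scal^2\leqslant(1+\varepsilon)D\int_M\scal^2+\varepsilon DC,
\end{displaymath}
where $C$ depends neither on $\varepsilon$ nor on $D$. Divide by $D$ and let $\varepsilon$ tend to zero to obtain~\eqref{eq:lower}.
\end{proof}

\begin{example}
Quotients of the bidisc by irreducible torsion-free cocompact lattices in $\mathrm{PSL}_2(\Rset)\times\mathrm{PSL}_2(\Rset)$ have $b^1=0$ by~\cite{MatsushimaShimura}, and their finite coverings are of the same kind. So $(*)$ holds for every connected sum of such surfaces and their blow-ups.
\end{example}

The argument spends one factor $\Zset/p$ of the Galois group on each relative phase. If the fundamental groups of the summands have bounded order, it therefore handles only a bounded number of them. Whether $(*)$ holds for long sums of simply-connected surfaces is not decided here.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

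\end{document}
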